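\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\LP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tn}{\widetilde\nabla}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\TGRE}{\mathcal{TGRE}}
\newcommand{\sm}{\mathsf m}
\newcommand{\sk}{\mathsf k}
\newcommand{\sN}{\mathsf N}
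\newcommand{\sr}{\mathsf r}
\newcommand{\sfs}{\mathsf s}
\newcommand{\sT}{\mathsf T_\eps}
\newcommand{\one}{\mathbf 1}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\vt}{\vartheta}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\divx}{\operatorname{div}_x}

\title[Navier--Stokes--Fourier limit of the Landau equation]{On the Navier--Stokes--Fourier limit of the Landau equation: a variational approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the incompressible Navier--Stokes--Fourier system from the inhomogeneous Landau equation with Coulomb interaction, globally in time and for large data. The limit holds for renormalised solutions with defect measure whose initial relative entropy is of the order of the squared Knudsen number. For well-prepared data, the limiting velocity is a Leray solution. The result follows from a compactness theorem and a lower bound for the entropy--dissipation functional of the Landau equation.
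\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the inhomogeneous (kinetic) \emph{Landau equation} with Coulomb interaction in the diffusive scaling:
\begin{equation}\label{Landau}
\eps\partial_tf+v\cdot\nabla_xf=\eps^{-1}Q(f,f)\quad\text{on}\quad\R_+\times\T^3\times\R^3,\qquad f|_{t=0}=f_0.
\end{equation}
Here $f_t(x,v)\ge0$ is the particle density of a plasma, and the small parameter $\eps$ is both the Knudsen number and the Mach number. We write $z=v-v_*$, $f_*=f(t,x,v_*)$, $\nabla=\nabla_v$ and $\nabla_*=\nabla_{v_*}$. The collision term is
\[
Q(f,f)=\nabla\cdot\int_{\R^3}a(z)\big(f_*\nabla f-f\nabla_*f_*\big)\dd v_*,\qquad a(z)=\frac1{|z|}\Big(\Id-\frac{z\otimes z}{|z|^2}\Big).
\]
Let $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. Formal expansions predict that, when $f=M+O(\eps)$, the fluctuations of velocity and temperature obey the \emph{Navier--Stokes--Fourier system}
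\begin{equation}\label{NSF}
\partial_tu+u\cdot\nabla_xu+\nabla_xP=\nu\Delta_xu,\qquad\divx u=0,\qquad
\partial_t\vt+u\cdot\nabla_x\vt=\kappa\Delta_x\vt .
\end{equation}

Both models have global weak solutions for large data: the renormalised solutions with defect measure of Villani \cite{Vil96} for \eqref{Landau}, and the solutions of Leray \cite{Ler34} for \eqref{NSF}. The programme of Bardos, Golse and Levermore \cite{BGL93} asks for a passage from kinetic to fluid weak solutions that uses only the physical a priori bounds. It has been completed for the Boltzmann equation. To our knowledge it has remained open for the Landau equation, and we carry it out here.

Section~\ref{sec:structure} recalls the variational structure in which the proof is formulated. Section~\ref{sec:related} surveys earlier work, and Section~\ref{sec:main} states the results.

\subsection{Variational structure}\label{sec:structure}

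Let $\sigma=a^{1/2}$. The Landau gradient is $\tn\phi=\sigma(z)(\nabla\phi-\nabla_*\phi_*)$, and $\tn\cdot$ is minus its adjoint. Following Duong and He \cite{DH25}, we split \eqref{Landau} into the transport grazing rate equation
\begin{equation}\label{TGRE}
\eps\partial_tf+v\cdot\nabla_xf+\frac1{2\eps}\tn\cdot U=0
\end{equation}
and the constitutive relation $U=-ff_*\tn\log f$. The relative entropy, the entropy dissipation and the action are
\begin{gather*}
\cH(f)=\int_{\T^3\times\R^3}\Big(f\log\frac fM-f+M\Big),\\
\cD(f)=\frac12\int_{\T^3\times\R^6}ff_*|\tn\log f|^2,\qquad
\cA(f,U)=\frac12\int_{\T^3\times\R^6}\frac{|U|^2}{ff_*}.
\end{gather*}
They combine into the functional
\[
\cJ^\eps_t(f,U)=\frac{\cH(f_t)-\cH(f_0)}{\eps^2}+\frac1{2\eps^4}\int_0^t\big(\cD(f_s)+\cA(f_s,U_s)\big)\dd s .
\]
Formally, $\cJ^\eps_t$ is nonnegative along \eqref{TGRE} and vanishes exactly on solutions of \eqref{Landau}.

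The fluid system splits in the same way. It consists of the balance laws
\begin{equation}\label{balance}
\partial_tu+\divx(u\otimes u+\Sigma)+\nabla_xP=0,\qquad\divx u=0,\qquad\partial_t\vt+\divx(u\vt+F)=0,
\end{equation}
where $\Sigma$ is symmetric and traceless, and of the laws of Newton and Fourier
\begin{equation}\label{constitutive}
\Sigma=-\nu(\nabla_xu+\nabla_xu^{T}),\qquad F=-\kappa\nabla_x\vt .
\end{equation}
With $\cE(u,\vt)=\int_{\T^3}(\frac12|u|^2+\frac54\vt^2)$, the corresponding functional is
\[
\cJ_t=\cE(u_t,\vt_t)-\cE(u_0,\vt_0)+\frac12\int_0^t\!\!\int_{\T^3}\Big(\nu|\nabla_xu|^2+\frac{5\kappa}2|\nabla_x\vt|^2+\frac{|\Sigma|^2}{2\nu}+\frac{5|F|^2}{2\kappa}\Big).
\]

\subsection{Related work}\label{sec:related}

For the Boltzmann equation with angular cutoff, conditional limits were obtained in \cite{BGL93,LM01}. Golse and Saint-Raymond removed the conditions for bounded kernels \cite{GSR04} and for hard potentials \cite{GSR09}. Levermore and Masmoudi \cite{LM10} included soft potentials. The result closest to ours is due to Ars\'enio \cite{Ars12}. He treated Boltzmann kernels without angular cutoff, for which the solutions of \cite{AV02} carry a defect measure.

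For the Landau equation, the limit has been justified for regular solutions; see Guo \cite{Guo06}, Rachid \cite{Rac21}, and Carrapatoso, Rachid and Tristani \cite{CRT22}. These results are perturbative and do not reach Leray solutions. Several obstacles arise for large data. The operator $Q$ has no gain and loss parts, its coefficients are only integrable in $x$, and its linearisation has no spectral gap. Moreover, it is not known whether the defect measure vanishes. (For the Boltzmann equation with hard potentials, this last question is the subject of the recent preprint \cite{LN26}.)

The functional $\cJ^\eps$ is of the type proposed for GENERIC systems in \cite{DPZ13}. It was made rigorous for the homogeneous Landau equation in \cite{CDDW24}, and for delocalised collisions in \cite{EH24,DH25}. Such functionals have been used for the grazing collision limit \cite{DGH25} and for the diffusive limit of linear Boltzmann equations \cite{BBB20}. Functionals related to $\cJ$ describe large deviations of incompressible fluids \cite{QY98,GHW23}.

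\subsection{Hydrodynamic limit}\label{sec:main}

Throughout, $\eps$ tends to zero along a sequence, $\LP$ is the Leray projector, and $\nu,\kappa>0$ are given by \eqref{nu-kappa}. For a function $\xi$ of $v$ we set
\[
\mu^\eps[\xi]=\frac1\eps\int_{\R^3}\xi\,(f^\eps-M)\dd v,\qquad\text{and we write}\qquad\xi_0=\frac{|v|^2}5-1 .
\]
Renormalised solutions and the class $\TGRE^\eps_T$ of solution pairs of \eqref{TGRE} are specified in Definition~\ref{def:pair}. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $f^\eps$ be renormalised solutions of \eqref{Landau}. Assume that $\eps^{-2}\cH(f_0^\eps)\to\cH_0<\infty$, and that the initial values of $\mu^\eps[v]$ and $\mu^\eps[\xi_0]$ converge in distributions to $u^{\rm in}$ and $\vt^{\rm in}$. Then, along a subsequence,
\[
\LP\mu^\eps[v]\to u\quad\text{and}\quad\mu^\eps[\xi_0]\to\vt\quad\text{in }\cD'(\T^3),\text{ locally uniformly in }t\ge0.
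\]
The pair $(u,\vt)\in C_w(\R_+;L^2)\cap L^2_{\rm loc}(\R_+;H^1)$ is a weak solution of \eqref{NSF} with initial value $(\LP u^{\rm in},\vt^{\rm in})$, and for all $t\ge0$,
\begin{equation}\label{Leray}
\frac12\|u_t\|_{L^2}^2+\nu\int_0^t\|\nabla_xu_s\|_{L^2}^2\dd s\le\cH_0-\frac54\|\vt^{\rm in}\|_{L^2}^2 .
\end{equation}
In particular, if the data are well prepared, that is, $\cH_0=\cE(\LP u^{\rm in},\vt^{\rm in})$, then $u$ is a Leray solution.
\end{theorem}

Any $u^{\rm in},\vt^{\rm in}\in L^2$ with $\divx u^{\rm in}=0$ arise from well-prepared data. Indeed, one can take $f_0^\eps=M(1+\eps g_0\one_{\{|g_0|\le\eps^{-1/2}\}})$ with $g_0=u^{\rm in}\cdot v+\frac52\vt^{\rm in}\xi_0$.

We deduce Theorem~\ref{thm:main} from a statement that does not assume the constitutive relation.

\begin{theorem}\label{thm:var}
Let $(f^\eps,U^\eps)\in\TGRE^\eps_T$ satisfy
\begin{equation}\label{bound}
\sup_\eps\sup_{t\in[0,T]}\big(\eps^{-2}\cH(f^\eps_0)+\cJ^\eps_t(f^\eps,U^\eps)\big)<\infty .
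\end{equation}
Then there are a subsequence, a constant $\varpi$, and a weak solution of \eqref{balance} with $u,\vt\in C_w([0,T];L^2)\cap L^2(0,T;H^1)$ and $\Sigma,F\in L^2((0,T)\times\T^3)$, such that the following hold.
\begin{enumerate}
\item We have $\LP\mu^\eps[v]\to u$ and $\mu^\eps[\xi_0]\to\vt$ in $\cD'(\T^3)$, uniformly on $[0,T]$. In the sense of distributions,
\[
\eps^{-1}(f^\eps-M)\to M\Big(u\cdot v+\vt\frac{|v|^2-5}2+\varpi\frac{|v|^2}5\Big).
\]
\item For every $t\in[0,T]$,
\[
\liminf_{\eps\to0}\big(\eps^{-2}\cH(f^\eps_0)+\cJ^\eps_t(f^\eps,U^\eps)\big)\ge\cE(u_0,\vt_0)+\cJ_t .
\]
\item If $U^\eps=-f^\eps f^\eps_*\tn\log f^\eps$, then \eqref{constitutive} holds.
\end{enumerate}
\end{theorem}

Two ingredients follow \cite{DH25}. The grazing rate is treated as an independent unknown, controlled only through the action. Velocity derivatives are controlled only through the dissipation, by means of the linear system of Desvillettes \cite{Des15}. The latter step needs bounds on the hydrodynamic quantities, which in \cite{DH25} follow from the delocalisation of collisions. Here they hold only where $f$ is close to $M$. We show in Section~\ref{sec:compact} that the remaining set of times and positions carries a vanishing part of the fluctuation. In the limit the two quadratic terms exchange roles: the action produces the gradients in $\cJ$, and the dissipation produces the fluxes.

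Several other ingredients are borrowed. The square-root fluctuation and the scheme of truncated conservation laws are those of \cite{GSR04,GSR09}. That a defect measure can disappear in the hydrodynamic limit was shown in \cite{Ars12}. The acoustic waves are treated as in \cite{LM99}. Our level-set estimate is in the spirit of the kinetic De Giorgi method \cite{GIMV19}.

Section~\ref{sec:pre} contains the definitions and the estimates that hold at fixed $(t,x)$. Both theorems are proved in Section~\ref{sec:limit}. Section~\ref{sec:outlook} lists what remains open, and Appendix~\ref{app} provides the averaging lemma.

\section{Preliminaries}\label{sec:pre}

We fix the notation in Section~\ref{sec:notation} and the class of curves in Section~\ref{sec:curves}. The transport coefficients are defined in Section~\ref{sec:lin}. Section~\ref{sec:Fisher} draws three consequences from the entropy dissipation.

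\subsection{Notations}\label{sec:notation}

We set $\T^3=\R^3/\mathbb Z^3$, $\Omega_T=(0,T)\times\T^3$, $\sT=\eps\partial_t+v\cdot\nabla_x$, $\jv=(1+|v|^2)^{1/2}$ and $\sm=M\dd v$. The scalar product and norm of $L^2(\sm)$ are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$, and we put $\|\phi\|_-=\|\jv^{-3/2}\phi\|$. For vector fields depending on $(v,v_*)$ we use
\[
(p,q)=\frac12\iint p\cdot q\dd\sm\dd\sm_*,\qquad\|p\|_*^2=(p,p).
\]
All these quantities are taken at fixed $(t,x)$. The $L^2(\sm)$-orthogonal projection onto $\cN=\operatorname{span}\{1,v_1,v_2,v_3,|v|^2\}$ is denoted by $\mathsf P$. It is also bounded for $\|\cdot\|_-$.

We fix a radial $\chi\in C_c^\infty(B_2;[0,1])$ with $\chi=1$ on $B_1$, and set $\chi_L=\chi(\cdot/L)$ and $R=|\log\eps|$. Gaussian integrals over $\{|v|>R\}$ are then smaller than any power of $\eps$. We denote by $P_N$ the Fourier multiplier in $x$ with symbol $\chi_{2^N}$. Constants $C$ do not depend on $\eps$. A function of $(t,x)$ is called \emph{negligible}, and is written $o_1$, if it tends to zero in $L^1(\Omega_T)$. We will often use that, for $c>0$,
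\begin{equation}\label{kernel}
\sup_{v_*}\int_{\R^3}M^c\,\mathsf K(z)\dd v<\infty,\qquad\text{where }\mathsf K(z)=|z|^{-1}+|z|^{-2}.
\end{equation}

\subsection{Assumptions on curves}\label{sec:curves}

We take $U$ to be odd under the exchange of $v$ and $v_*$, since its even part does not contribute to \eqref{TGRE}. Then \eqref{TGRE} reads $\eps\sT f=\nabla\cdot j$ with $j=-\int\sigma U\dd v_*$.

\begin{definition}\label{def:pair}
A pair $(f,U)$ with $f\ge0$ belongs to $\TGRE_T^\eps$ if
\begin{enumerate}
\item $f\in C([0,T];\cD'(\T^3\times\R^3))$, $\sup_t\cH(f_t)<\infty$, and $\iint\jv^2f_t\le\iint\jv^2f_0$ for all $t$;
\item $\sqrt f\in H^1_{\rm loc}(\R^3_v)$ for a.e.\ $(t,x)$, and $\int_0^T(\cD(f_t)+\cA(f_t,U_t))\dd t<\infty$;
\item for every concave $\beta\in C^2([0,\infty))$ with $\beta'$ compactly supported,
\begin{equation}\label{renorm}
\eps\sT\beta(f)\ge\nabla\cdot(\beta'(f)j)-\beta''(f)\nabla f\cdot j\quad\text{in }\cD'(\Omega_T\times\R^3).
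\end{equation}
\end{enumerate}
We call $f$ a \emph{renormalised solution} of \eqref{Landau} if the pair $(f,-ff_*\tn\log f)$ belongs to $\TGRE^\eps_T$ for all $T$ and satisfies the entropy inequality $\cJ^\eps_t\le0$ for all $t$.
\end{definition}

The terms in \eqref{renorm} are locally integrable; see Section~\ref{sec:TGRE}.

\begin{remark}
The solutions of \cite{Vil96,AV04}, which exist for all data of finite mass, energy and entropy, are of this kind. (On the torus no spatial moment is needed.) They conserve mass and satisfy the energy and entropy inequalities, which gives (1) and $\cJ_t^\eps\le0$. By \cite[Theorem 1]{Des15}, a function of $v$ with finite mass, energy, entropy and dissipation satisfies $\int\jv^{-3}|\nabla\sqrt f|^2<\infty$, which gives (2). With $\bar a=a*f$, $\bar b=\nabla\cdot\bar a$ and $\bar c=\nabla\cdot\bar b$, the right-hand side of \eqref{renorm} takes the usual form
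\[
\nabla\cdot\big(\nabla\cdot(\bar a\beta(f))-2\bar b\beta(f)\big)-\beta''(f)\,\bar a\nabla f\cdot\nabla f-\bar c\,\big(f\beta'(f)-\beta(f)\big).
\]
If the inequality is given for strictly concave $\beta$ only, one adds $\delta s/(1+s)$ to $\beta(s)$ and lets $\delta\to0$. Our proofs use nothing beyond Definition~\ref{def:pair}.
\end{remark}

From now on we assume \eqref{bound} and drop the index $\eps$ from $f$ and $U$. We define $G,h,g,q$ and $p$ by
\[
G=\frac fM=h^2,\quad h=1+\frac\eps2g\ge0,\quad q=\frac2{\eps^2}\sigma(h_*\nabla h-h\nabla_*h_*),\quad U=-\eps^2MM_*hh_*\,p,
\]
with $p=0$ where $hh_*=0$. The fields $p$ and $q$ are odd under exchange, and
\begin{equation}\label{j}
\cD=\eps^4\int_{\T^3}\|q\|_*^2,\qquad\cA=\eps^4\int_{\T^3}\|p\|_*^2,\qquad j=\eps^2Mh\int h_*\,\sigma p\dd\sm_* .
\end{equation}
The constitutive relation is equivalent to $p=q$. We also set $\sk=\mathsf Pg$, $g^\perp=g-\sk$, $S=\{v: h>5/4\}$, and
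\[
n=\|g\|,\qquad\sN=\|g^\perp\|_-,\qquad\sr=n^2\min(1,\eps n),\qquad\sfs=\eps^{-2}\int_Sf\dd v\le Cn^2 .
\]
The quantity $G\log G-G+1$ is at least $(h-1)^2$, at least $\frac12G\log K$ when $G>K\ge8$, and at least $Gy-e^y$ for every $y$. Taking $y=\jv^2/4$, we deduce from \eqref{bound} that
\begin{gather}
\sup_t\int_{\T^3}n^2+\int_{\Omega_T}\big(\|p\|_*^2+\|q\|_*^2\big)\le C,\label{apriori}\\
\sup_t\iint_{\{G>K\}}f\le\frac{C\eps^2}{\log K},\qquad\sup_t\iint_{\{|v|>R\}}\jv^2f\le C\eps^2.\label{tails}
\end{gather}

\subsection{The linearised operator}\label{sec:lin}

The linearised Landau operator $\cL$ is defined by $\langle\cL\phi,\psi\rangle=(\tn\phi,\tn\psi)$, and its kernel is $\cN$. The functions
\[
A=v\otimes v-\frac{|v|^2}3\Id,\qquad B=\frac{|v|^2-5}2\,v
\]
are orthogonal to $\cN$. We use the following known fact; see \cite{DL97} for solvability and \cite{DYY21} for the pointwise bounds. There are unique smooth $\hat A,\hat B\perp\cN$ with $\cL\hat A=A$ and $\cL\hat B=B$ such that
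\begin{equation}\label{Burnett}
|\partial^\alpha\hat A|+|\partial^\alpha\hat B|\le C_{\alpha,\delta}M^{-\delta}\qquad\text{for all multi-indices }\alpha\text{ and all }\delta>0 .
\end{equation}
By invariance under orthogonal transformations, $\langle\hat A,B\rangle=\langle\hat B,A\rangle=0$, and there are $\nu,\kappa>0$ with
\begin{equation}\label{nu-kappa}
\langle\hat A_{ij},A_{kl}\rangle=\nu\Big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\frac23\delta_{ij}\delta_{kl}\Big),\qquad\langle\hat B_i,B_j\rangle=\frac52\kappa\,\delta_{ij}.
\end{equation}
Bessel's inequality therefore gives, for every vector field $r$,
\begin{equation}\label{Bessel}
\|r\|_*^2\ge\frac1{2\nu}|(\tn\hat A,r)|^2+\frac2{5\kappa}|(\tn\hat B,r)|^2 .
\end{equation}

\subsection{Entropy dissipation and Fisher information}\label{sec:Fisher}

The three lemmas below hold for a.e.\ $(t,x)$. The first adapts the argument of \cite{Des15} and \cite[Section 2.4]{DH25} so as to measure the distance from $\cN$.

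\begin{lemma}\label{lem:relax}
We have $\sN\le C\big(\eps\|q\|_*+n\min(1,\eps n)\big)$.
\end{lemma}

\begin{proof}
Since $\sN\le n$, we may assume that $\delta:=\|h-1\|=\eps n/2$ is below a small absolute constant. Set $D=\eps^2\|q\|_*$ and $r=z\times(h_*\nabla h-h\nabla_*h_*)$. As $|\sigma y|^2=|z|^{-3}|z\times y|^2$, we have
\[
\iint|z|^{-3}|r|^2\dd\sm\dd\sm_*\le D^2 .
\]
The Gram matrix of $1,v_1,v_2,v_3$ in $L^2(B_1,h\dd v)$ is within $C\delta$ of the one for $h=1$. Hence there are $\zeta_1,\zeta_2,\zeta_3$, supported in $B_1$ and bounded by $C$, with $\int\zeta_ih\dd v=0$ and $\int\zeta_ihv\dd v=e_i$. Integrating $r$ against $\zeta_i(v_*)$ gives the linear system
\[
e_i\times\nabla h=-h\,\ell_i-r_i,\qquad r_i=\int\zeta_i(v_*)\,r\dd v_*,\qquad i=1,2,3,
\]
where $\ell_i$ is affine in $v$. Since $|z|\le2\jv$ for $v_*\in B_1$, we have $\|r_i\|_-\le CD$. The identity $y=-\frac12\sum_ie_i\times(e_i\times y)$ now yields a vector $b$ and a matrix $H$ with
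\[
\nabla h=h(b+Hv)+\mathsf e,\qquad\|\mathsf e\|_-\le CD .
\]
Substituting back, we find $r=hh_*\,z\times Hz+z\times(h_*\mathsf e-h\mathsf e_*)$, and so
\[
\iint_{B_1\times B_1}hh_*|z\times Hz|\dd v\dd v_*\le CD .
\]
Write $H=c\Id+H^\circ$ with $H^\circ$ traceless. If $hh_*$ is replaced by $1$, the last integral becomes a norm of $H^\circ$, and the replacement costs at most $C\delta|H^\circ|$. Thus $|H^\circ|\le CD$, and
\[
\nabla(h-1)=b+cv+(h-1)(b+cv)+\mathsf e',\qquad\|\mathsf e'\|_-\le CD .
\]
Testing with $\chi e_i$ and $\chi v$ gives $|b|+|c|\le C\delta+C\delta(|b|+|c|)+CD$, so that $|b|+|c|\le C(\delta+D)$. Consequently,
\[
\big\|\nabla\big(h-b\cdot v-\tfrac c2|v|^2\big)\big\|_-\le C(\delta^2+D).
\]
The Hessian of $-\log(\jv^{-3}M)$ is at least $\frac58\Id$, so $\jv^{-3}\sm$ satisfies a Poincar\'e inequality. Hence $\|g-\xi\|_-\le C\eps(n^2+\|q\|_*)$ for some $\xi\in\cN$. We conclude by applying $\Id-\mathsf P$.
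\end{proof}

The next bound is for a truncated Fisher information and needs no ellipticity. A similar integration by parts underlies the theory of renormalised solutions \cite{Lio94,Vil96}.

\begin{lemma}\label{lem:Fisher}
Let $\varphi\in C_c([0,\infty))$ be nonnegative, $\Phi(s)=\int_1^s\tau\varphi(\tau)\dd\tau$, and $L\ge1$. Then
\[
X_{\varphi,L}:=\iint\jv^4\chi_L^2\,\varphi(h)\,h_*^2|\sigma\nabla h|^2\dd\sm\dd\sm_*\le C_\varphi\big(\eps^4L^4\|q\|_*^2+\eps^2\sfs+\eps n\|\Phi(h)\|\big).
\]
\end{lemma}

\begin{proof}
Let $\omega=\jv^4\chi_L^2$ and $\tilde f=f-M$. The Sobolev embedding gives $f\in L^1\cap L^3_{\rm loc}$, so $X_{\varphi,L}$ is finite. In one of the two factors we insert $h_*\sigma\nabla h=\frac{\eps^2}2q+h\sigma\nabla_*h_*$. The term with $q$ is at most $\frac12X_{\varphi,L}+C\eps^4L^4\|q\|_*^2$. The other term converges absolutely, so we may integrate by parts in $v_*$ after a truncation at infinity. Using $a(z)v_*=a(z)v$, we find that it equals
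\[
\frac12\int M\omega\,\nabla\Phi(h)\cdot\mathsf b\dd v,\qquad\mathsf b=(\nabla\cdot a)*\tilde f+(a*\tilde f)v .
\]
Since $\nabla\cdot a=-2z/|z|^3$ and $\nabla\cdot(\nabla\cdot a)=-8\pi\delta_0$, an integration by parts in $v$ bounds this by
\[
C\int M^{3/4}|\Phi(h)|\big(|\tilde f|+\mathsf K*|\tilde f|\big)\dd v .
\]
Now $|\tilde f|\le f\one_S+3M|h-1|$. By \eqref{kernel} and the boundedness of $\Phi$, the first part contributes at most $C\eps^2\sfs$. By \eqref{kernel} and Schur's test, the second contributes at most $C\|\Phi(h)\|\,\|h-1\|$.
\end{proof}

The last lemma expresses the non-hydrodynamic moments of $g$ through $q$.

\begin{lemma}\label{lem:bilinear}
If $\phi$ is a component of $\hat A$ or $\hat B$, then
\[
\Big|\frac1\eps\langle\cL\phi,g\rangle-(\tn\phi,q)-\frac14\langle\cL\phi,\sk^2\rangle\Big|\le Cn\sN .
\]
\end{lemma}

\begin{proof}
Let $Y=MM_*\,a(z)(\nabla\phi-\nabla_*\phi_*)$. By \eqref{Burnett}, the function $(\nabla-\nabla_*)\cdot Y$ is bounded by $C(MM_*)^{7/8}|z|^{-1}$, and it is even under exchange. Hence
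\[
\cB(h_1,h_2)=-\frac12\iint h_1(v)h_2(v_*)\,(\nabla-\nabla_*)\cdot Y\dd v\dd v_*
\]
is symmetric and satisfies $|\cB(h_1,h_2)|\le C\|h_1\|_-\|h_2\|_-$. Integration by parts, after a truncation at infinity, gives
\[
\cB(1,1)=0,\qquad\cB(g,1)=\tfrac12\langle\cL\phi,g\rangle,\qquad2\eps^{-2}\cB(h,h)=(\tn\phi,q).
\]
Since $\sigma\nabla\sk=\sigma\nabla_*\sk_*$, we have $\sigma(\sk_*\nabla\sk-\sk\nabla_*\sk_*)=-\frac12\tn(\sk^2)$. Thus $\cB(\sk,\sk)=-\frac12\langle\cL\phi,\sk^2\rangle$. Expanding $h=1+\eps g/2$, we obtain
\[
(\tn\phi,q)=\eps^{-1}\langle\cL\phi,g\rangle+\tfrac12\cB(g,g).
\]
It remains to note that $|\cB(g,g)-\cB(\sk,\sk)|\le Cn\sN$.
\end{proof}

\section{Hydrodynamic limit}\label{sec:limit}

In Section~\ref{sec:TGRE} we renormalise \eqref{TGRE} around $M$ and estimate the defect measure. Section~\ref{sec:compact} establishes compactness. We pass to the limit term by term in Section~\ref{sec:pass}, and conclude in Section~\ref{sec:proof}.

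\subsection{Transport grazing rate equation}\label{sec:TGRE}

Let $K\ge1$, let $E\subset\{v:G\le K\}$, and let $\varphi$ be as in Lemma~\ref{lem:Fisher}. We apply the Cauchy--Schwarz inequality to \eqref{j}, and use \eqref{kernel} and $f\le M(2+\eps^2g^2)$. This gives
\begin{align}
\int_E|j|\dd v&\le C_K\eps^2\|p\|_*\big(\sm(E)+\eps^2n^2\big)^{1/2},\label{j1}\\
\int_{E\cap\{|v|>R\}}\jv^2|j|\dd v&\le C_K\eps^{4}\|p\|_*(1+n),\label{j2}\\
\int_{\{\varphi(h)=1\}}\jv^2\chi_L|\nabla G\cdot j|\dd v&\le C_\varphi\eps^2\|p\|_*X_{\varphi,L}^{1/2}.\label{j3}
\end{align}
Together with Lemma~\ref{lem:Fisher}, these bounds show that $\one_{\{f\le K\}}(|j|+|\nabla f\cdot j|)$ is locally integrable in all variables.

\begin{lemma}\label{lem:renorm}
For every $\beta\in C^2([0,\infty))$ with $\beta'$ compactly supported, there is a Radon measure $m_\beta$ on $\Omega_T\times\R^3$ such that
\begin{equation}\label{renormG}
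\eps M\,\sT\beta(G)=\nabla\cdot(\beta'(G)j)-\beta''(G)\nabla G\cdot j+m_\beta .
\end{equation}
If $\beta$ is concave, then $m_\beta\ge0$. If $\tilde\beta$ is another such function and $|\beta''|\le-\tilde\beta''$, then $|m_\beta|\le m_{\tilde\beta}$.
\end{lemma}

\begin{proof}
Equation \eqref{renormG} defines a distribution $m_\beta$, which is linear in $\beta$. It suffices to show that $m_\beta\ge0$ for concave $\beta$, since this can then be applied to $\tilde\beta\pm\beta$.

Let $\phi\ge0$ be a test function and $\eta_\delta$ a mollifier on $\R$. We use \eqref{renorm} for the nonlinearity $f\mapsto s\beta(f/s)$ and the test function $\phi\,\eta_\delta(s-M(v))$, and integrate over $s>0$. The only term in which $\eta_\delta$ is differentiated contains
\[
\int\beta'(f/s)\,\nabla\eta_\delta(s-M)\dd s=\nabla M\int\eta_\delta(s-M)\,\partial_s\big[\beta'(f/s)\big]\dd s\ \longrightarrow\ -\beta''(G)\frac{f\nabla M}{M^2}.
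\]
We let $\delta\to0$ by dominated convergence. Since $\nabla G=\nabla f/M-f\nabla M/M^2$, the resulting inequality is $m_\beta(\phi)\ge0$.
\end{proof}

We fix a concave $\beta_0$ with $\beta_0''=-1$ on $[0,3]$ and $\beta_0'=0$ on $[4,\infty)$.

\begin{lemma}\label{lem:defect}
We have
\[
\int_{\Omega_T}\int_{\{G\le4\}}\chi_R|\nabla G\cdot j|\dd v+\int\chi_R\dd m_{\beta_0}\le C\eps^3 .
\]
\end{lemma}

\begin{proof}
Take $\varphi=1$ on $[0,2]$. Then $|\Phi(h)|\le C|h-1|$, so Lemma~\ref{lem:Fisher} and \eqref{apriori} give $\int_{\Omega_T}X_{\varphi,R}\le C\eps^2$. The first bound follows from \eqref{j3}.

For the second, we test \eqref{renormG} with $\chi_R(v)$ times a cutoff in time. Since $|\beta_0(G)-\beta_0(1)|\le C\eps|g|$, the left-hand side contributes at most $C\eps^3$. The divergence term is controlled by \eqref{j2}, and the remaining term by the first bound.
\end{proof}

\subsection{Compactness}\label{sec:compact}

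We apply velocity averaging to each level set of $g$ separately.

\begin{lemma}\label{lem:level}
Let $\psi\in C_c^\infty(\R^3)$, and let $\Theta\in C^2(\R)$ satisfy $\Theta'=0$ outside $[-2,2]$. For small $\eps$ and $1\le\lambda\le1/(2\eps)$, the function $w=\psi(v)\Theta(g/\lambda)$ satisfies the assumptions of Lemma~\ref{lem:average} with $\Lambda=C$. If $\Theta=0$ on $[-1,1]$, one can take $\Lambda=C\lambda^{-2}$. In particular, for every $\delta>0$,
\begin{equation}\label{level}
\big|\big\{(t,x)\in\Omega_T:\ \sm(\{|g|>2\lambda\})>\delta\big\}\big|\le C_\delta\,\lambda^{-20/9}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\Theta(g/\lambda)=\beta(G)$, where $\beta'$ is supported in $[\frac14,\frac94]$, $|\beta'|\le C(\eps\lambda)^{-1}$ and $|\beta''|\le C(\eps\lambda)^{-2}$. By \eqref{renormG},
\[
\sT w=\nabla\cdot\Big(\frac{\psi\,\beta'(G)j}{\eps M}\Big)-\frac{\beta'(G)}\eps\,j\cdot\nabla\frac\psi M+\frac\psi{\eps M}\big(m_\beta-\beta''(G)\nabla G\cdot j\big).
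\]
By Lemmas~\ref{lem:renorm} and~\ref{lem:defect}, the last term has mass at most $C\lambda^{-2}$. Let $E=\{v:\beta'(G)\ne0\}$. By \eqref{j1}, the field inside the divergence and the second term have mass at most
\[
C\lambda^{-1}\int_{\Omega_T}\|p\|_*\big(\sm(E)+\eps^2n^2\big)^{1/2}.
\]
This is bounded by \eqref{apriori}. If $\Theta=0$ on $[-1,1]$, then $\sm(E)\le n^2/\lambda^2$, so it is at most $C\lambda^{-2}$. In that case also $\|w_t\|_{L^1}\le C\lambda^{-2}$.

To obtain \eqref{level}, we take $\Theta\ge0$ equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. We take $\psi=M\chi_L$ with $\sm(\{|v|>L\})\le\delta/2$, and apply \eqref{average2}.
\end{proof}

The exponent in \eqref{level} exceeds $2$, which rules out concentration of $n^2$ at the scale $n\sim1/\eps$.

\begin{proposition}\label{prop:r}
The function $\sr$ is negligible.
\end{proposition}

\begin{proof}
By \eqref{apriori}, it suffices to show that $\int_{\{\eps n>c\}}n^2\to0$ for every $c\in(0,1)$. Let $K\ge8$ and $\tau_K=4\eps^{-2}\int_{\{G>K\}}f\dd v$. Since $\eps^2g^2=4(h-1)^2$, we have
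\[
\eps^2n^2\le\frac{c^2}4+4K\,\sm\big(\{\eps|g|>c/2\}\big)+\eps^2\tau_K .
\]
Let $Z\subset\Omega_T$ be the set where the middle term exceeds $c^2/4$. By \eqref{level} with $\lambda=c/(4\eps)$, we have $|Z|\le C_{c,K}\,\eps^{20/9}$. On $Z$ we use $n^2\le5K\eps^{-2}+\tau_K$. On $\{\eps n>c\}\setminus Z$ we have $n^2\le2\tau_K$. By \eqref{tails},
\[
\int_{\{\eps n>c\}}n^2\le C_{c,K}\,\eps^{2/9}+\frac C{\log K}.
\]
We let $\eps\to0$ and then $K\to\infty$.
\end{proof}

\begin{corollary}\label{cor:negligible}
For every $k\ge0$, the following functions are negligible:
\[
\sN^2,\qquad\int\jv^k\min(|g^\perp|,\eps^{-1})^2\dd\sm,\qquad\eps^{-2}\int_S\jv^k\dd\sm,\qquad\sfs .
\]
\end{corollary}

\begin{proof}
Lemma~\ref{lem:relax} gives $\sN^2\le C(\eps^2\|q\|_*^2+\sr)$. By H\"older's inequality, the second function is at most
\[
\eps^{-1/2}\int\jv^k|g^\perp|^{3/2}\dd\sm\le C\eps^{-1/2}\sN^{3/2}\le C\big(\eps\|q\|_*^{3/2}+\sr\big).
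\]
On $S$, one of $|g^\perp|$ and $|\sk|$ exceeds $1/(4\eps)$. The first case contributes to the third function at most $16$ times the second function. Since $|\sk|\le Cn\jv^2$, the other case contributes at most $C\eps^{-2}\min(1,\eps^3n^3)\le C\sr$. Finally, $\sfs\le K\eps^{-2}\sm(S)+\tau_K$, and we let $\eps\to0$ and then $K\to\infty$.
\end{proof}

\begin{proposition}\label{prop:compact}
For every $\xi\in\cN$,
\[
\lim_{N\to\infty}\limsup_{\eps\to0}\big\|(1-P_N)\langle\xi,g\rangle\big\|_{L^2(\Omega_T)}=0 .
\]
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{equi}
\lim_{y\to\infty}\limsup_{\eps\to0}\int_{\{\|\sk\|>y\}}\|\sk\|^2=0 .
\end{equation}
As $\cN$ is finite dimensional, there is $c_1\in(0,1)$ with $\sm(B_1\cap\{|\sk|>c_1\|\sk\|\})\ge c_1$ whenever $\sk\ne0$. By Chebyshev's inequality there is $c_2>0$ such that $\sN\le c_2\|\sk\|$ then implies $\sm(\{|g|>c_1\|\sk\|/2\})>c_1/2$. For $4/c_1\le y\le1/\eps$, the estimate \eqref{level} with $\lambda=c_1y/4$ gives
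\[
\big|\{\|\sk\|>y,\ \sN\le c_2\|\sk\|\}\big|\le Cy^{-20/9}.
\]
Where $\|\sk\|>1/\eps$, we have $\|\sk\|^2\le\sr$. Summing over dyadic levels, we obtain
\[
\int_{\{\|\sk\|>y\}}\|\sk\|^2\le Cy^{-2/9}+\int_{\Omega_T}\big(c_2^{-2}\sN^2+\sr\big),
\]
which proves \eqref{equi}.

Now choose $\Theta$ as in Lemma~\ref{lem:level}, with $\Theta(s)=s$ on $[-1,1]$ and $|\Theta(s)|\le|s|$. Let $\varrho=\langle\xi\chi_L,\lambda\Theta(g/\lambda)\rangle$. Since $|g|\one_{\{|g|>\lambda\}}\le2|g^\perp|+2|\sk|\one_{\{|\sk|>\lambda/2\}}$, we have
\[
|\langle\xi,g\rangle-\varrho|\le\|\xi(1-\chi_L)\|\,n+C_L\Big(\sN+\|\sk\|\min\big(1,\|\sk\|/\lambda\big)\Big).
\]
By \eqref{apriori}, Corollary~\ref{cor:negligible} and \eqref{equi}, the right-hand side tends to zero in $L^2(\Omega_T)$ as $\eps\to0$, $\lambda\to\infty$ and $L\to\infty$, in this order. For fixed $L$ and $\lambda$, the function $(1-P_N)\varrho$ is uniformly bounded. Multiplying it by its decomposition \eqref{average1} gives
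\[
\|(1-P_N)\varrho\|_{L^2}^2\le C\big(\|\varrho^a\|_{L^2}+\|\varrho^b\|_{L^1}\big)\le C2^{-N/6},
\]
uniformly in $\eps$.
\end{proof}

\subsection{Passing to the limit}\label{sec:pass}

We pass to a subsequence along which $g,p,q$ converge weakly in their $L^2$ spaces to $\bar g,\bar p,\bar q$. We define $u^\eps=\langle v,g\rangle$, $\vt^\eps=\langle\xi_0,g\rangle$ and $\varpi^\eps=\langle|v|^2/3,g\rangle$, so that
\[
\sk=u^\eps\cdot v+\vt^\eps\frac{|v|^2-5}2+\varpi^\eps\frac{|v|^2}5 .
\]
Since $\sN\to0$ in $L^2$, the limit $\bar g$ has the same form, with the weak limits $u,\vt,\varpi$ as coefficients. We set
\[
\Sigma=(\tn\hat A,\bar q),\qquad F=\tfrac25(\tn\hat B,\bar q).
\]

Let $\beta_1\in C^2$ be concave, with $\beta_1(s)=s$ on $[0,2]$ and $\beta_1'=0$ on $[4,\infty)$. We introduce the truncated moments
\[
\tilde\mu[\xi]=\frac1\eps\int\xi\chi_R\,(\beta_1(G)-1)\dd\sm .
\]
We have $G-1=\eps g+\eps^2g^2/4$ and $|\beta_1(G)-1-\eps g|\le C\eps^2g^2$. Hence \eqref{apriori} and \eqref{tails} show that, for $\xi\in\cN$,
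\begin{equation}\label{same}
\mu^\eps[\xi],\ \ \mu^\eps[\xi\chi_R],\ \ \tilde\mu[\xi]\ \text{ and }\ \langle\xi,g\rangle\ \text{ differ by at most }C\eps R^2\text{ in }L^1(\T^3),
\end{equation}
for every $t\in[0,T]$. The second of these moments is continuous in time with values in $\cD'(\T^3)$. Testing \eqref{renormG} with $\xi\chi_R$ gives the approximate conservation law
\begin{equation}\label{local}
\partial_t\tilde\mu[\xi]+\frac1\eps\divx\tilde\mu[v\xi]=\mathsf c_\xi+\mathsf d_\xi,
\end{equation}
where
\[
\mathsf c_\xi=-\frac1{\eps^3}\int\big(\beta_1'(G)\,j\cdot\nabla(\xi\chi_R)+\xi\chi_R\,\beta_1''(G)\nabla G\cdot j\big)\dd v,
\]
and $\mathsf d_\xi$ is the $(t,x)$-marginal of $\eps^{-3}\xi\chi_R\,m_{\beta_1}$.

\subsubsection{Collision term}
We show that $\mathsf c_\xi$ is negligible for $\xi\in\cN$. By \eqref{j2}, we may replace $\nabla(\xi\chi_R)$ by $\nabla\xi$. The function $p\cdot\sigma\nabla\xi$ is odd under exchange, because $\sigma\nabla\xi=\sigma\nabla_*\xi_*$. Therefore
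\[
\frac1{\eps^3}\int\beta_1'(G)\,j\cdot\nabla\xi\dd v=\frac1\eps\iint hh_*\,\beta_1'(G)\big(1-\beta_1'(G_*)\big)\,p\cdot\sigma\nabla\xi\dd\sm\dd\sm_* .
\]
The integrand vanishes unless $h\le2$ and $v_*\in S$. By \eqref{kernel}, this expression is bounded by $C\|p\|_*\sfs^{1/2}$, which is negligible.

For the second part of $\mathsf c_\xi$, we take $\varphi$ supported in $(\frac54,3)$ and equal to $1$ on $[\sqrt2,2]$. Then $|\Phi(h)|\le C\one_S$, so $\|\Phi(h)\|\le C\eps\sfs^{1/2}$. Lemma~\ref{lem:Fisher} gives
\[
\eps^{-2}X_{\varphi,R}\le C\big(\eps^2R^4\|q\|_*^2+\sfs+n\sfs^{1/2}\big)=o_1 .
\]
By \eqref{j3}, the second part is at most $C\|p\|_*(\eps^{-2}X_{\varphi,R})^{1/2}$, which is negligible as well.

\subsubsection{Defect term}
We integrate \eqref{local} with $\xi=\jv^2$ over $(s,t)\times\T^3$. By the previous step and \eqref{same}, for a.e.\ $s<t$,
\[
0\le\mathsf d_{\jv^2}\big((s,t)\times\T^3\big)\le\int_{\T^3}\big(\mu^\eps[\jv^2\chi_R](t)-\mu^\eps[\jv^2\chi_R](s)\big)+o(1),
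\]
uniformly in $s$ and $t$. We let $s\downarrow0$ and $t\uparrow T$. Using \eqref{same} again and Definition~\ref{def:pair}(1), we obtain
\[
\mathsf d_{\jv^2}(\Omega_T)\le\frac1\eps\iint\jv^2(f_T-f_0)+o(1)\le o(1).
\]
Every $\xi\in\cN$ satisfies $|\xi|\le C\jv^2$, and $m_{\beta_1}\ge0$. Hence the right-hand side of \eqref{local} tends to zero in total variation for all $\xi\in\cN$.

\subsubsection{Flux term}
Let $\zeta=\cL\phi$ be a component of $A$ or $B$. On $S^c$ we have $\beta_1(G)-1=\eps g+\eps^2g^2/4$, and on $S$ we have $|\beta_1(G)-1-\eps g|\le Ch$. By Corollary~\ref{cor:negligible} and the Cauchy--Schwarz inequality, $\eps^{-2}\int_S\jv^3h\dd\sm$ is negligible. As $\beta_1$ is bounded, removing $\chi_R$ costs less than any power of $\eps$. Thus
\[
\frac1\eps\tilde\mu[\zeta]=\frac1\eps\langle\zeta,g\rangle+\frac14\langle\zeta,g^2\one_{S^c}\rangle+o_1 .
\]
We next replace $g^2\one_{S^c}$ by $\sk^2$. Since $\sm(S)\le C\min(1,\eps^2n^2)$, we have
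\[
\int_S\jv^3\sk^2\dd\sm\le Cn^2\sm(S)^{1/2}\le C\sr .
\]
On $S^c$ we have $|g|\le2/\eps$, and so $|g|\le|\sk|+2\min(|g^\perp|,\eps^{-1})$. Therefore
\[
\int_{S^c}\jv^3|g^2-\sk^2|\dd\sm\le C\sN\Big(n^2+\int\jv^9\min(|g^\perp|,\eps^{-1})^2\dd\sm\Big)^{1/2}=o_1 .
\]
With Lemma~\ref{lem:bilinear}, we arrive at $\eps^{-1}\tilde\mu[\zeta]=\frac12\langle\zeta,\sk^2\rangle+(\tn\phi,q)+o_1$. Evaluating the Gaussian integrals gives
\begin{equation}\label{flux}
\begin{aligned}
\frac1\eps\tilde\mu[A]&=u^\eps\otimes u^\eps-\frac{|u^\eps|^2}3\Id+(\tn\hat A,q)+o_1,\\
\frac2{5\eps}\tilde\mu[B]&=u^\eps\Big(\vt^\eps+\frac25\varpi^\eps\Big)+\frac25(\tn\hat B,q)+o_1 .
\end{aligned}
\end{equation}

For $\xi=v$, $\xi_0$ and $|v|^2/3$, the law \eqref{local} reads
\begin{equation}\label{system}
\begin{aligned}
\partial_t\tilde\mu[v]+\frac1\eps\nabla_x\tilde\mu\big[\tfrac{|v|^2}3\big]+\divx\frac1\eps\tilde\mu[A]&=o(1),\\
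\partial_t\tilde\mu[\xi_0]+\divx\frac2{5\eps}\tilde\mu[B]&=o(1),\\
\partial_t\tilde\mu\big[\tfrac{|v|^2}3\big]+\frac5{3\eps}\divx\tilde\mu[v]+\divx\frac2{3\eps}\tilde\mu[B]&=o(1),
\end{aligned}
\end{equation}
with errors measured in total variation. Multiplying by $\eps$ shows that $\divx u=0$ and $\nabla_x\varpi=0$. Integrating the third equation over $\T^3$ shows that $\varpi$ is constant.

Up to negligible terms, the fluxes \eqref{flux} are bounded in $L^2(0,T;L^1(\T^3))$. We test the first equation with divergence-free fields and the second with smooth functions, and integrate in time. By \eqref{same} and the continuity of $\mu^\eps[\xi\chi_R]$, the resulting relations hold between any two times in $[0,T]$, up to a uniform $o(1)$. The Arzel\`a--Ascoli theorem then shows that each Fourier mode of $\LP u^\eps$ and $\vt^\eps$ converges uniformly on $[0,T]$. With \eqref{apriori} and Proposition~\ref{prop:compact}, we obtain
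\begin{equation}\label{strong}
u,\vt\in C_w([0,T];L^2),\qquad\LP u^\eps\to u\ \text{ and }\ \vt^\eps\to\vt\quad\text{strongly in }L^2(\Omega_T).
\end{equation}

\subsubsection{Acoustic term}
Write $u^\eps=\LP u^\eps+\nabla_x\psi^\eps$. Then $\nabla_x\psi^\eps\rightharpoonup0$ and $\varpi^\eps\rightharpoonup\varpi$. In view of \eqref{flux} and \eqref{strong}, the balance laws \eqref{balance} follow once we prove that
\begin{equation}\label{acoustic}
\LP\divx(\nabla_x\psi^\eps\otimes\nabla_x\psi^\eps)\to0,\qquad\divx(\varpi^\eps\nabla_x\psi^\eps)\to0\qquad\text{in }\cD'(\Omega_T).
\end{equation}
By Proposition~\ref{prop:compact}, it is enough to do this for $P_N\psi^\eps$ and $P_N\varpi^\eps$ with $N$ fixed.

We apply $P_N$ to \eqref{system}, and subtract from the unknowns the time primitives of the right-hand sides. This produces trigonometric polynomials $\psi$ and $\varsigma$ that are bounded and absolutely continuous in time. By \eqref{same}, the pair $(\nabla_x\psi,\varsigma)$ differs uniformly by $o(1)$ from $(P_N\nabla_x\psi^\eps,P_N\varpi^\eps)$. It satisfies
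\[
\eps\partial_t\nabla_x\psi+\nabla_x\varsigma=o_1,\qquad\eps\partial_t\varsigma+\tfrac53\Delta_x\psi=o_1 .
\]
Hence
\begin{align*}
\divx(\nabla_x\psi\otimes\nabla_x\psi)&=\nabla_x\big(\tfrac12|\nabla_x\psi|^2-\tfrac3{10}\varsigma^2\big)-\tfrac35\eps\partial_t(\varsigma\nabla_x\psi)+o_1,\\
\divx(\varsigma\nabla_x\psi)&=-\eps\partial_t\big(\tfrac12|\nabla_x\psi|^2+\tfrac3{10}\varsigma^2\big)+o_1,
\end{align*}
and \eqref{acoustic} follows.

\subsubsection{Transport term}
We divide \eqref{renormG} for $\beta_1$ by $\eps^2$ and test it with $\phi\in C_c^\infty(\R^3_v)$. By Lemmas~\ref{lem:renorm} and~\ref{lem:defect}, the last two terms have mass $O(\eps)$. Thus
\[
\sT\text{-moments satisfy}\quad
\eps\partial_t\tilde\mu[\phi]+\divx\tilde\mu[v\phi]=-\iint hh_*\,\beta_1'(G)\,p\cdot\sigma\nabla\phi\dd\sm\dd\sm_*+O(\eps).
\]
Since $|hh_*\beta_1'(G)-1|\le C\eps(|g|+|g_*|)$, the field $hh_*\beta_1'(G)\sigma\nabla\phi$ converges strongly in $L^2$ to $\sigma\nabla\phi$, by \eqref{kernel} and \eqref{apriori}. As $\bar p$ is odd, the limit is
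\[
\langle\phi,v\cdot\nabla_x\bar g\rangle=-(\tn\phi,\bar p).
\]
By \eqref{Burnett}, this extends to $\phi=\hat A$ and $\phi=\hat B$, upon replacing $\phi$ by $\phi\chi_L$ and letting $L\to\infty$. We have $v\cdot\nabla_x\bar g=A:\nabla_xu+B\cdot\nabla_x\vt$, so \eqref{nu-kappa} gives
\begin{equation}\label{gradients}
(\tn\hat A,\bar p)=-\nu(\nabla_xu+\nabla_xu^T),\qquad(\tn\hat B,\bar p)=-\tfrac52\kappa\nabla_x\vt .
\end{equation}
In particular, $u,\vt\in L^2(0,T;H^1)$.

\subsubsection{Entropy term}
Fix $t\in[0,T]$. Let $\phi=b(x)\cdot v+\frac52c(x)\xi_0$ with $b,c$ smooth and $\divx b=0$. Young's inequality gives
\[
\eps^{-2}\cH(f_t)\ge\frac1\eps\iint\phi\,(f_t-M)-\frac1{\eps^2}\iint\big(e^{\eps\phi}-1-\eps\phi\big)M .
\]
The right-hand side converges to $\int_{\T^3}(b\cdot u_t+\frac52c\vt_t)-\cE(b,c)$. Optimising over $b$ and $c$, we obtain
\begin{equation}\label{entropy}
\liminf_{\eps\to0}\eps^{-2}\cH(f_t)\ge\cE(u_t,\vt_t).
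\end{equation}

\subsection{Proof of Theorems~\ref{thm:var} and~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
The balance laws, the regularity of the limit and part (1) were obtained in Section~\ref{sec:pass}; here we also use \eqref{same} and $\eps^{-1}(f-M)=M(g+\eps g^2/4)$. By \eqref{j},
\[
\eps^{-2}\cH(f_0)+\cJ^\eps_t=\eps^{-2}\cH(f_t)+\frac12\int_0^t\!\!\int_{\T^3}\big(\|p\|_*^2+\|q\|_*^2\big).
\]
The inequality \eqref{Bessel}, together with \eqref{gradients} and $\divx u=0$, gives
\[
\int_{\T^3}\|\bar p\|_*^2\ge\int_{\T^3}\Big(\nu|\nabla_xu|^2+\frac{5\kappa}2|\nabla_x\vt|^2\Big),\qquad\|\bar q\|_*^2\ge\frac{|\Sigma|^2}{2\nu}+\frac{5|F|^2}{2\kappa}.
\]
Part (2) now follows from weak lower semicontinuity and \eqref{entropy}. Under the assumption of part (3) we have $\bar p=\bar q$, and then \eqref{gradients} is \eqref{constitutive}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
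Since $\cJ^\eps_t\le0$, the bound \eqref{bound} holds for every $T$. Theorem~\ref{thm:var} and a diagonal argument give a global weak solution of \eqref{NSF}. It has the stated initial value because the convergence is uniform up to $t=0$. Inserting \eqref{constitutive} in part (2), we obtain
\begin{equation}\label{total}
\cE(u_t,\vt_t)+\int_0^t\!\!\int_{\T^3}\Big(\nu|\nabla_xu|^2+\frac{5\kappa}2|\nabla_x\vt|^2\Big)\le\cH_0 .
\end{equation}
It remains to remove the temperature. Let $\gamma\in C^2(\R)$ have bounded first and second derivatives. We mollify the equation for $\vt$ in $x$, multiply it by $\gamma'$ of the mollified function, and integrate. Since $u\cdot\nabla_x\vt\in L^1(\Omega_T)$ and $\int u\cdot\nabla_x\gamma(\vt)=0$, removing the mollifier gives
\[
\int_{\T^3}\gamma(\vt_t)+\kappa\int_0^t\!\!\int_{\T^3}\gamma''(\vt)|\nabla_x\vt|^2=\int_{\T^3}\gamma(\vt^{\rm in}).
\]
We take $\gamma(0)=\gamma'(0)=0$ and let $0\le\gamma''\uparrow\frac52$. Subtracting the resulting identity from \eqref{total} gives \eqref{Leray}.
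\end{proof}

\section{Further discussion and outlook}\label{sec:outlook}

\subsection{Chain rules}
For smooth solutions of \eqref{balance}, differentiating $\cE$ gives
\[
\cJ_t=\frac12\int_0^t\!\!\int_{\T^3}\Big(\frac1{2\nu}\big|\Sigma+\nu(\nabla_xu+\nabla_xu^T)\big|^2+\frac5{2\kappa}|F+\kappa\nabla_x\vt|^2\Big).
\]
For weak solutions, this identity would contain the energy equality for Leray solutions, which is open. We therefore do not deduce \eqref{constitutive} from $\cJ_t\le0$, but pass to the limit in $p=q$. On the kinetic side, we prove that the defect measure disappears from the conservation laws as $\eps\to0$. We do not prove that it vanishes for fixed $\eps$.

\subsection{Other settings}
Theorem~\ref{thm:var} is the lower-bound half of an evolutionary $\Gamma$-convergence statement, and recovery sequences remain to be constructed. For ill-prepared data we obtain a weak solution of \eqref{NSF}, but the right-hand side of \eqref{Leray} also contains the initial entropy that is not carried by $(\LP u^{\rm in},\vt^{\rm in})$. It would be natural to remove this excess, and to treat domains with boundary and self-consistent electric fields.

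\appendix
\section{Velocity averaging}\label{app}

The following is a variant of the classical averaging lemmas with measure data; compare \cite{DLM91}. We include the proof because we need uniformity in $\eps$ and the precise dependence on $\Lambda$.

\begin{lemma}\label{lem:average}
Let $\eps\in(0,1)$. Let $w$ be a function on $\Omega_T\times\R^3$ with $|w|\le L$ and $\sT w=S_0+\nabla\cdot S_1$, where $S_0$ and $S_1$ are measures. Assume that $w$, $S_0$ and $S_1$ are supported in $\{|v|\le L\}$, and that
\[
\sup_t\|w_t\|_{L^1}+|S_0|(\Omega_T\times\R^3)+|S_1|(\Omega_T\times\R^3)\le\Lambda .
\]
Let $\varrho=\int w\dd v$. Then for every integer $N\ge0$,
\begin{equation}\label{average1}
(1-P_N)\varrho=\varrho^a+\varrho^b,\qquad\|\varrho^a\|_{L^2(\Omega_T)}^2+\|\varrho^b\|_{L^1(\Omega_T)}\le C2^{-N/3}\Lambda,
\end{equation}
and for every $\delta>0$,
\begin{equation}\label{average2}
|\{|\varrho|>\delta\}|\le C_\delta\,\Lambda^{10/9}.
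\end{equation}
The constants may depend on $L$ and $T$, but not on $\eps$, $\Lambda$ or $N$.
\end{lemma}

\begin{proof}
We extend $w$ by zero to all times. This adds to $S_0$ a measure of mass at most $2\eps\Lambda$. For $\tau>0$,
\[
w=\frac1\tau\int_0^\tau w(t-\eps s,x-sv,v)\dd s+\int_0^\tau\Big(1-\frac s\tau\Big)(\sT w)(t-\eps s,x-sv,v)\dd s .
\]
We integrate in $v$ and apply $P_i-P_{i-1}$, where $i>N$. Call the two resulting terms $\varrho_i^a$ and $\varrho_i^b$.

In the Fourier variables $(\omega,\ell)$ dual to $(t,x)$, the first term acts on $w$ by a multiplier of modulus at most $\min(1,2/(\tau|\eps\omega+\ell\cdot v|))$. The square of this multiplier has integral at most $C/(\tau|\ell|)$ over $v\in B_L$. Since $\|w\|_{L^2}^2\le C\Lambda$, Plancherel's theorem gives $\|\varrho_i^a\|_{L^2}^2\le C\Lambda/(2^i\tau)$.

In the second term we use
\[
\int(\nabla\cdot S_1)(t,x-sv,v)\dd v=s\divx\int S_1(t,x-sv,v)\dd v,
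\]
which gives $\|\varrho_i^b\|_{L^1}\le C(\tau+2^i\tau^2)\Lambda$. Choosing $\tau=2^{-2i/3}$ and summing over $i>N$ proves \eqref{average1}.

Finally, $\|P_N\varrho\|_{L^\infty}\le C_12^{3N}\Lambda$. If $C_1\Lambda>\delta/2$, then \eqref{average2} is trivial. Otherwise, let $N$ be the largest integer with $C_12^{3N}\Lambda\le\delta/2$. Then $2^{-N/3}\le C_\delta\Lambda^{1/9}$, and \eqref{average2} follows from \eqref{average1} and Chebyshev's inequality.
\end{proof}

\end{document}
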